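\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=145mm,textheight=230mm,centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\title[The sharp integrability exponent for projections]{The sharp integrability exponent for orthogonal projections of Frostman measures in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
Vergara and Yi showed that a planar $s$-Frostman measure can have no projection in the weak $L^p$ space given by the Sobolev exponent. We treat projections from $\R^d$ onto $n$-planes for all $n<s<d$. For $n\ge2$ the critical exponent $p_*$ is larger than the Sobolev exponent, and we compute it explicitly. We construct an Ahlfors $s$-regular measure with no projection in $L^{p_*,\infty}$. Conversely, from the Kakeya maximal estimate in $\R^{n+1}$, for which a proof has recently been released, we deduce that almost all projections of every $s$-Frostman measure lie in $L^p$ for $p<p_*$. We also find the exact dimension above which almost all projections have continuous densities. It is at most $n+\sqrt n$, whereas the Sobolev embedding requires $2n$.
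\end{abstract}
\maketitle

\section{Introduction}
By the projection theorem of Marstrand \cite{Marstrand} and Mattila \cite{Mattila75}, a Borel subset of $\R^d$ of dimension larger than $n$ projects onto a set of positive measure in almost every $n$-plane. A finer problem is to decide how strongly a measure carried by the set can concentrate after projection. The classical tool is the energy method of Kaufman \cite{Kaufman} in its Fourier form \cite{Mattila15}.

Fix integers $1\le n<d$ and a real number $n<s<d$. A compactly supported Borel measure $\mu$ on $\R^d$ is \emph{$s$-Frostman} if $\mu(B(x,r))\le Cr^s$ for all balls. It is \emph{Ahlfors $s$-regular} if it is nonzero and also $\mu(B(x,r))\ge r^s/C$ for $x\in\operatorname{spt}\mu$ and $r\le1$. For a subspace $V$, let $\pi_V$ be the orthogonal projection and put $\nu_V=(\pi_V)_\#\mu$. We identify absolutely continuous measures with their densities. If $\mu$ is $s$-Frostman, then $\nu_V\in H^\alpha(V)$ for $\alpha<(s-n)/2$ and almost every $V$ in the Grassmannian $G(d,n)$. Hence, for almost every $V$,
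\begin{equation}\label{eq:sobolev}
 \nu_V\in L^p,\qquad 1\le p<\frac{2n}{2n-s},
\end{equation}
when $s<2n$, and $\nu_V$ is continuous when $s>2n$; see \cite[Section~3.1]{DOV}.

Peres and Schlag \cite[Section~9.2(ii)]{PS} asked for the best exponent in the plane. Orponen \cite{Orponen} proved that it is $2/(2-s)$. Vergara \cite[Theorem~1]{Vergara} and Yi \cite[Proposition~3.2]{Yi1} then constructed measures with no projection in $L^{2/(2-s),\infty}$, and Yi's measure is Ahlfors regular. For $n\ge2$, Peres and Schlag \cite[Section~6]{PS} suggested that the threshold $2n$ is not optimal.

The obstruction to integrability is a heavy box. If $\nu_V\in L^{p,\infty}$ with $1<p\le\infty$, where $L^{\infty,\infty}=L^\infty$, then integrating the decreasing rearrangement gives
\begin{equation}\label{eq:weak}
 \nu_V(J)\le C|J|^{1-1/p}\qquad\text{for every rectangular box }J\subset V.
\end{equation}
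To state the power at which this can fail, define
\begin{equation}\label{eq:beta}
 \beta_i=\frac ns+\min\Bigl\{\frac1i,\ \frac ns-\frac{(n-1)(s-n)}{si}\Bigr\},
 \qquad \beta=\max_{1\le i\le d-n}\beta_i,
\end{equation}
where $i$ is an integer. The number $\beta$ is continuous and strictly decreasing in $s$, and it equals $1$ at
\begin{equation}\label{eq:sstar}
 s_*=n+\max_{1\le i\le d-n}\min\Bigl\{\frac n{i-1},\ \frac{ni}{n+i-1}\Bigr\},
\end{equation}
with $n/0=\infty$. For $s\le s_*$ put $p_*=\beta/(\beta-1)\in(2,\infty]$.

\begin{theorem}\label{thm:example}
Let $n<s<d$ and $s\le s_*$. There is a compact set $E\subset\R^d$ such that $\lambda=\mathcal H^s|_E$ is Ahlfors $s$-regular and
\[
 \sup_J\frac{(\pi_V)_\#\lambda(J)}{|J|^{1/\beta}}=\infty\qquad\text{for every }V\in G(d,n),
\]
where $J$ ranges over the boxes in $V$. Consequently no projection of $\lambda$ onto an $n$-plane belongs to $L^{p_*,\infty}$.
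\end{theorem}

The converse uses the Kakeya maximal estimate in $\R^{n+1}$. Let $f_\delta^*(e)$ be the supremum of the averages of $|f|$ over tubes of length $1$, radius $\delta$ and direction $e$. The estimate states that
\begin{equation}\label{eq:K}\tag{K}
 \|f^*_\delta\|_{L^{n+1}(S^n)}\le C_\varepsilon\delta^{-\varepsilon}\|f\|_{L^{n+1}(\R^{n+1})},\qquad\varepsilon>0,\quad0<\delta<1.
\end{equation}
For $n=1$ it is due to C\'ordoba \cite{Cordoba}, and for $n=2$ it is the main result of \cite{OAI1}. For all $n$ it follows, by known implications (see \cite{Tao}), from the local smoothing theorem of \cite{OAI2}, of which \cite{Wang} is an exposition. Since \cite{OAI1,OAI2} are recent preprints, we keep \eqref{eq:K} visible as a hypothesis.

\begin{theorem}\label{thm:positive}
Assume \eqref{eq:K}, and let $\mu$ be $s$-Frostman on $\R^d$ with $n<s<d$. If $s\le s_*$, then $\nu_V\in L^p$ for all $1\le p<p_*$ and almost every $V\in G(d,n)$. If $s>s_*$, then $\nu_V$ is continuous for almost every $V$.
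\end{theorem}

Together, the theorems determine the universal range of integrability for all $d,n,s$, endpoint included. The range is the same for Frostman and for Ahlfors regular measures, and the same for one projection as for almost all. For $n=1$ we have $p_*=2/(2-s)$, so Theorem~\ref{thm:example} contains the planar endpoint results of Vergara and Yi. For $n\ge2$ we have $\beta<2n/s$, so \eqref{eq:sobolev} is never sharp. For example, if $n=2$ and $d\ge4$, then $s_*=10/3$ and
\[
 p_*=\frac{6-s}{6-2s}\ \text{ on }(2,\tfrac83],\qquad
 p_*=\frac{4+s}{4-s}\ \text{ on }[\tfrac83,3],\qquad
 p_*=\frac{10-s}{10-3s}\ \text{ on }[3,\tfrac{10}3].
\]
The two entries in \eqref{eq:sstar} are monotone in opposite directions and equal $\sqrt n$ at $i=\sqrt n+1$. Thus $s_*\le n+\sqrt n$. If $d\ge n+\sqrt n$, the choice $i=\lceil\sqrt n\rceil$ gives $s_*>n+\sqrt n-1$.

Bounds that also integrate over $V$ were obtained by D\k{a}browski, Orponen and Villa \cite{DOV} and by Liu \cite{Liu}. Yi \cite{Yi1,Yi2} determined all such mixed-norm ranges for $n=1$. For $n\ge2$, the paper \cite{Yi2} gives partial results, poses the classification as an open problem, and relates the case $n=d-1$ to \eqref{eq:K}. In that case Theorem~\ref{thm:positive} amounts to an interpolation; the work lies in higher codimension. Hong, Liang and Shen \cite[Theorem~1.6 and its proof]{HLS} derived continuity of projections from Kakeya estimates. Under \eqref{eq:K} their condition is $s>d-(d-n-1)/n$, which is $s>7/2$ for $(d,n)=(4,2)$. We do not address the mixed-norm ranges.

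We add two complements. The first shows that, for large $d$, the continuity threshold is $n+\sqrt n+O(\log n)$ independently of \eqref{eq:K}. The second deduces \cite[Conjecture~1.8]{HLS} from \eqref{eq:K}, so interior points can appear well below $s_*$.

\begin{proposition}\label{prop:more}
\textup{(a)} Let $n\ge2$, $N=n+\lceil\log_2n\rceil+3$ and $N+\sqrt N\le s<d$. Without assuming \eqref{eq:K}, almost all projections of an $s$-Frostman measure onto $n$-planes are continuous.

\textup{(b)} Assume \eqref{eq:K}. If $E\subset\R^d$ is a Borel set with $\dim_{\mathrm H}E>n+1$, then $\pi_V(E)$ has nonempty interior for almost every $V\in G(d,n)$.
\end{proposition}

\subsection*{Idea of the proof}
The planar examples are built from Orponen's segments. We replace them by pieces of planes of dimension $n+i-1$, taken from an $i$-parameter family such that every projection has rank less than $n$ on some member. At angular resolution $1/N$ we need about $N^i$ pieces. One of them, of diameter $L$, then projects into a box of volume $L^n/N$. Taking $L$ as small as the Frostman condition allows produces $\beta_i$. To reach the endpoint we share the orientations among parents and generations, as in \cite{Vergara,Yi1}. To keep Ahlfors regularity we use Yi's device of shearing a product set.

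For Theorem~\ref{thm:positive} we factor $\pi_V$ through an $(n+1)$-plane $U\supset V$ and apply \eqref{eq:K} in $U$, following Bourgain \cite{Bourgain} and \cite{HLS}. The gain comes from varying $U$ while $V$ stays fixed. Suppose that a typical fibre of $\pi_U$ of unit thickness carries mass $Z$, spread over a distance $\rho$. By positivity, the corresponding fibre of $\pi_V$ carries mass at least of order $\rho Z$. When studying fibres of $\pi_V$ of a given mass, we may therefore discard the points where $\rho Z$ is much larger. The remainder is controlled by a moment estimate for $Z$ in terms of $\rho$, which we prove by counting simplices according to their shape.

Throughout we write
\[
 u=s-n,\qquad j=\lfloor u\rfloor+1,\qquad\sigma=u-j+1\in[0,1),\qquad\langle z\rangle=\max\{1,|z|\}.
\]
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $d,n,s$ and on fixed exponents. When a large scale $R$ is present, $A\lessapprox B$ means $A\le C_\varepsilon R^\varepsilon B$ for every $\varepsilon>0$. The symbol $\E$ denotes an average over subspaces with respect to the invariant probability measure. Choosing $V$ and then $U\supset V$ gives the same distribution as choosing $U$ and then $V\subset U$. A \emph{dyadic} number is an element of $\{1,2,4,\dots\}$.

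\section{A packing lemma for planes with nearby slopes}
Formula \eqref{eq:beta} can be written as
\begin{equation}\label{eq:beta2}
 \beta_i=\frac ns+\frac{s-n(u-i+1)_+}{si}.
\end{equation}
This is nondecreasing for $i\le j$ and decreasing for $i\ge j+1$. Until the end of Section~\ref{sec:iteration}, fix $i\in\{j,j+1\}$ with $i\le d-n$ and $\beta_i=\beta$, and put
\[
 m=n+i-1,\qquad\tau=(s-m)_+\in[0,1).
\]
Then $s<m+1\le d$ and $i\beta=1+(i-\tau)n/s$. We work in $\R^{m+1}=\R^m\times\R\subset\R^d$. A \emph{plane of slope} $a\in\R^m$ is a set $\{(x,t):t=a\cdot x+c\}$.

\begin{lemma}\label{lem:packing}
Let $N=2^k$ be dyadic and $H=2^{\lfloor\tau k\rfloor}$. Let $a_1,\dots,a_H\in[-1,1]^m$ satisfy $|a_{h+1}-a_h|\le1/(2mN)$. There is a finite set $X\subset B(0,1/2)\subset\R^{m+1}$ such that, with $\delta=(\#X)^{-1/s}$:
\begin{enumerate}
\item $\delta\asymp1/N$, $\delta\le1/4$, and $X$ is $4\delta$-separated;
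\item $\#(X\cap B(x,r))\asymp(r/\delta)^s$ for $x\in X$ and $\delta\le r\le3$;
\item for every $h$, some plane of slope $a_h$ contains $\gtrsim\#X/H$ points of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le\alpha\le1$, let $C_\alpha$ consist of the numbers $\sum_{l=1}^k\epsilon_l2^{-l}$ with $\epsilon_l\in\{0,1\}$ and with $\epsilon_l=0$ whenever $\lfloor\alpha l\rfloor=\lfloor\alpha(l-1)\rfloor$. The product
\[
 P=(C_{(s-\tau)/m})^m\times C_\tau
\]
is $1/N$-separated and has $\asymp N^s$ points. A ball of radius $r\in[1/N,1]$ centred in $P$ contains $\asymp(Nr)^s$ of them.

Write $C_\tau=\{t_1<\dots<t_H\}$ and define $\Phi(x,t_h)=(x,t_h+a_h\cdot x)$ on $P$. The last coordinate of $\Phi(x,t_h)-\Phi(x',t_{h'})$ is
\[
 (t_h-t_{h'})+(a_h-a_{h'})\cdot x+a_{h'}\cdot(x-x').
\]
Since $|a_h-a_{h'}|\le|t_h-t_{h'}|/(2m)$, the middle term has modulus at most $|t_h-t_{h'}|/2$. Hence $\Phi$ is bi-Lipschitz with a constant depending only on $m$.

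Choose $T$ points of $B(0,1/4)$ with separation $\gtrsim T^{-1/(m+1)}$, and let $X$ be the union of the translates of $\Lambda T^{-1/s}\Phi(P)$ by these points. The number $\delta=(T\#P)^{-1/s}$ is comparable to $T^{-1/s}/N$, uniformly in $\Lambda$ and $T$. Fix $\Lambda$ so large that each translate is $4\delta$-separated. As $s<m+1$, we can then fix $T$ so large that $\delta\le1/4$ and the translates lie in $B(0,1/2)$ at mutual distance at least $4\delta$. Both choices depend only on $m$ and $s$. This gives (1). Property (2) is inherited from $P$, and the image of the layer $t=t_h$ in one translate gives (3).
\end{proof}

\section{A refinement step}
A \emph{generation} is a family of $K$ closed balls in $\R^{m+1}$ of radius $L=K^{-1/s}$, with $4L$-separated centres and with mass $1/K$ each. A \emph{sector} of width $w$ is an axis-parallel $i$-dimensional cube $S\subset\{0\}^{n-1}\times[-1,1]^i\subset\R^m$ of side $w$. We say that $S$ \emph{serves} $V\in G(d,n)$ if there are a unit vector $v\in V$ and a slope $a\in S$ such that the projection of $v$ to $\R^{m+1}$ is a multiple, possibly zero, of $(-a,1)$.

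Fix a generation and a sector of width $w\le1/(8m)$. Let $N$ be the largest dyadic number with $(8mwN)^i\le KN^\tau$; it exists because $\tau<i$. With $H$ as in Lemma~\ref{lem:packing},
\begin{equation}\label{eq:KN}
 K\asymp w^iN^{i-\tau},\qquad KH\asymp(wN)^i.
\end{equation}
The sector contains a cubical grid of spacing $1/(2mN)$ with $(\lfloor2mwN\rfloor+1)^i$ points. This number is either $1$ or at most $(4mwN)^i\le KN^\tau/2\le KH$. List the grid so that consecutive points are neighbours, and repeat the last point until there are $KH$ entries. Give each parent ball its own block of $H$ consecutive entries, and apply Lemma~\ref{lem:packing} to that block, rescaled to the parent. The balls of radius $L\delta$ about the resulting points lie inside their parents. There are $K\delta^{-s}$ of them, and they form a new generation.

Suppose that $S$ serves $V$, with $v$ and $a$ as above. Some slope in the list is within $O(1/N)$ of $a$. Consider the children whose centres lie on the corresponding plane given by (3). They have a common parent and total mass $\gtrsim1/(KH)$, and the function $z\mapsto z\cdot v$ varies by $O(L/N)$ on their union. They therefore project into a box $J\subset V$ with one side comparable to $L/N$ and the others comparable to $L$. By \eqref{eq:KN},
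\[
 |J|\asymp K^{-n/s}N^{-1}\asymp w^{-in/s}N^{-i\beta}.
\]
Thus every measure giving the children their prescribed masses satisfies
\begin{equation}\label{eq:peak}
 \frac{\nu_V(J)}{|J|^{1/\beta}}\gtrsim(wN)^{-i}\,w^{in/(s\beta)}N^i=w^{-\gamma},
 \qquad\gamma=i\Bigl(1-\frac n{s\beta}\Bigr)>0.
\end{equation}

\section{Iteration and proof of Theorem~\ref{thm:example}}\label{sec:iteration}
Begin with the unit ball. For each integer $A\ge8m$ in turn, divide $\{0\}^{n-1}\times[-1,1]^i$ into sectors of width $1/A$. Perform one refinement for each sector and each ordering of the last $i+1$ coordinates of $\R^{m+1}$. Let $L_k$ be the radius after $k$ refinements, and let $E$ be the intersection of the unions of the generations. Let $\mu$ be the probability measure on $E$ that gives mass $L_k^s$ to every ball of generation $k$.

\subsection*{Ahlfors regularity}
Let $x\in E$ and $L_k<r\le L_{k-1}$, and let $z$ be the centre of the ball of generation $k$ containing $x$. The ball $B(x,r)$ meets only one ball of generation $k-1$. Every child meeting $B(x,r)$ has its centre in $B(z,3r)$, and every child centred in $B(z,r)$ lies in $B(x,3r)$. Lemma~\ref{lem:packing}(2) gives
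\[
 \mu(B(x,r))\lesssim r^s\lesssim\mu(B(x,3r)).
\]
Hence $\mu$ is Ahlfors $s$-regular, and $\mu\asymp\mathcal H^s|_E$ by \cite[Theorem~6.9]{Mattila95}.

\subsection*{Projected masses}
Every $V\in G(d,n)$ contains a unit vector whose first $n-1$ coordinates vanish. Order the next $i+1$ coordinates so that one of largest modulus comes last. In this ordering, $V$ is served by a sector of width $1/A$ for every $A$. By \eqref{eq:peak}, there are boxes $J\subset V$ with $\nu_V(J)\gtrsim A^\gamma|J|^{1/\beta}$. Letting $A\to\infty$ and using \eqref{eq:weak} proves Theorem~\ref{thm:example}.\qed

\section{A moment estimate for the fibres}
Let $\mu_0$ be an $s$-Frostman measure. We may assume that it is supported in $B(0,1)$ and has constant $1$. For dyadic $R\ge2$, let $\mu$ be $R^s$ times the image of $\mu_0$ under $x\mapsto Rx$, so that
\[
 \operatorname{spt}\mu\subset B(0,R),\qquad\mu(B(x,r))\le r^s.
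\]
From now on $\nu_V$ denotes a projection of this rescaled measure. For a subspace $U$ put
\begin{gather*}
 T_U(x)=\{x':|\pi_U(x'-x)|\le1\},\\
 Z_U(x)=\mu(T_U(x)),\qquad Z_{U,\rho}(x)=\mu(T_U(x)\cap B(x,\rho)).
\end{gather*}
Let $Q$ run over a grid of cubes of diameter $\rho$ in $\R^d$, and $I$ over a grid of cubes of diameter $1$ in $U$. Comparing each cell with its neighbours gives, for $b\ge1$,
\begin{equation}\label{eq:grid}
 \int Z_{U,\rho}^b\dd\mu\asymp\sum_{Q,I}\mu(Q\cap\pi_U^{-1}I)^{b+1}.
\end{equation}
The row space of a standard Gaussian $N\times d$ matrix $G$ is uniformly distributed in $G(d,N)$ and independent of $\|G\|$. Restricting to the event $\|G\|\le1$ shows that, for random $U\in G(d,N)$ and fixed vectors $z_1,\dots,z_b$,
\begin{equation}\label{eq:gauss}
 \mathbb P(|\pi_Uz_i|\le1\text{ for all }i)\lesssim\mathbb P(|Gz_i|\le1\text{ for all }i).
\end{equation}

\begin{lemma}\label{lem:moment}
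Suppose that $0<\sigma<1$. For real $b\in[j,j+1]$ and $1\le\rho\le8R$,
\[
 \E_{U\in G(d,n+1)}\int Z_{U,\rho}^b\dd\mu\lessapprox R^s\rho^{(j-1)(b-1)+(\sigma b-1)_+}.
\]
\end{lemma}

\begin{proof}
Put $D=n+j\le d$, so that $s=D-1+\sigma$.

\emph{Step 1: reduction to $\R^D$.} Let $\Pi$ be the projection onto a random $D$-plane. Since $s<D$, for $x\in\operatorname{spt}\mu$ we have
\[
 \E_\Pi\int\langle\Pi(x-x')\rangle^{-s}\dd\mu(x')\lesssim\int\langle x-x'\rangle^{-s}\dd\mu(x')\lesssim\log R.
\]
Hence every Borel set has a subset of at least half its mass on which, for some fixed $\Pi$, the integral on the left is $O(\log R)$. Repeating this, we split $\mu$ into $O(\log R)$ such pieces and a remainder of mass at most $1$. The lemma is trivial for the remainder. By \eqref{eq:grid} and the triangle inequality, it suffices to treat one piece. We may thus assume that $\bar\mu=\Pi_\#\mu$, viewed as a measure on $\R^D$, satisfies
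\begin{equation}\label{eq:bar}
 \bar\mu(B(y,r))\lessapprox r^s,\qquad r\ge1.
\end{equation}

\emph{Step 2: counting simplices.} Let $b\in\{j,j+1\}$, so $b\le D$. Given $(x_0,\dots,x_b)$, let $\varsigma_1\ge\dots\ge\varsigma_b$ be the singular values of the matrix with columns $z_i=x_i-x_0$. The \emph{shape} of the tuple is $w=(w_1,\dots,w_b)$, where $w_i$ is the least dyadic number with $w_i\ge\varsigma_i$. We claim that
\begin{equation}\label{eq:count}
 \mu^{b+1}\{\text{shape }w\}\lessapprox R^s\max_{1\le r\le w_1}r^{(\sigma-1)b}\prod_{i=1}^bw_i^{D+1+b-2i}\min\{1,r/w_i\}.
\end{equation}

Set $w_i=1$ for $b<i\le D$, $M=\operatorname{diag}(w_1,\dots,w_D)$ and $\mathcal E=MB(0,1)$. Projection does not increase singular values, so the vectors $\Pi z_i$ lie in $O_0\mathcal E$ for some orthogonal matrix $O_0$. An orthogonal matrix $O'$ with $|O'_{ik}|\le w_i/w_k$ for all $i>k$ maps $\mathcal E$ into $D\mathcal E$. The entries below the diagonal are local coordinates on the orthogonal group near the identity. These matrices therefore have Haar measure
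\[
 \gtrsim\prod_{k<i}\frac{w_i}{w_k}=\prod_iw_i^{-(D+1-2i)}.
\]
With at least this probability, a random $O$ satisfies $\Pi z_i\in DO\mathcal E$ for all $i$. Hence
\begin{equation}\label{eq:rotate}
 \mu^{b+1}\{\text{shape }w\}\lesssim\prod_iw_i^{D+1-2i}\ \E_O\int\bar\mu(y+DO\mathcal E)^b\dd\bar\mu(y).
\end{equation}
Take a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $B(0,2D)$ and $\operatorname{spt}\hat\varphi\subset B(0,1)$, and put $\varphi_O(y)=\varphi(M^{-1}O^{-1}y)/\det M$. We have $y+DO\mathcal E\subset y'+2DO\mathcal E$ for $y'\in y+DO\mathcal E$. Averaging over $y'$ bounds the integral in \eqref{eq:rotate} by $C(\det M)^b\|\varphi_O*\bar\mu\|_{b+1}^{b+1}$.

A Littlewood--Paley decomposition gives $\varphi_O*\bar\mu=\sum_r\varphi_O*f_r$, summed over dyadic $r\le w_1$. Here $f_r$ is the convolution of $\bar\mu$ with an $L^1$-normalised Schwartz function at scale $r$, and $\hat f_r$ vanishes on $B(0,1/(2r))$ unless $r=w_1$. By \eqref{eq:bar},
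\[
 \|f_r\|_\infty\lessapprox r^{\sigma-1},\qquad\|f_r\|_2^2\le\|f_r\|_1\|f_r\|_\infty\lessapprox R^sr^{\sigma-1}.
\]
If $|\xi|\ge1/(2r)$ and $\hat\varphi_O(\xi)\ne0$, then the unit vector $O^{-1}\xi/|\xi|$ has $i$th coordinate of modulus at most $2r/w_i$ for every $i$. This event has probability $\lesssim\prod_i\min\{1,r/w_i\}$. Plancherel's theorem and the $L^\infty$ bound give
\[
 \E_O\|\varphi_O*f_r\|_{b+1}^{b+1}\lessapprox R^sr^{(\sigma-1)b}\prod_i\min\{1,r/w_i\}.
\]
This also holds for $r=w_1$, when the product is $1$. Summing the norms over $r$ proves \eqref{eq:count}.

\emph{Step 3: integer moments.} Let $\Sigma_b(w)$ be the expected $\mu^{b+1}$-measure of the tuples of shape $w$ with $x_1,\dots,x_b\in T_U(x_0)\cap B(x_0,\rho)$. Only the $O(\log^bR)$ shapes with $w_1\lesssim\rho$ occur. If $|Gz_i|\le1$ for all $i$, then $\varsigma_i|Ge_i|\le\sqrt b$ for the orthonormal left singular vectors $e_i$. The vectors $Ge_i$ are independent, so the probability in \eqref{eq:gauss} is $\lesssim\prod_iw_i^{-n-1}$. Therefore
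\[
 \Sigma_b(w)\lessapprox R^s\max_{1\le r\le w_1}r^{(\sigma-1)b}\prod_{i=1}^bw_i^{j+b-2i}\min\{1,r/w_i\}.
\]
For $i<j$ the $i$th factor is $\lesssim r\rho^{j+b-2i-1}$, and these bounds multiply to $r^{j-1}\rho^{(j-1)(b-1)}$. The factor with $i=j+1$, if present, is at most $1$. Thus
\begin{equation}\label{eq:shape}
 \Sigma_b(w)\lessapprox R^s\rho^{(j-1)(b-1)}\max_{1\le r\le w_1}r^{\sigma b-1}\cdot
 \begin{cases}\min\{1,r/w_j\},&b=j,\\ \min\{1,w_j/r\},&b=j+1.\end{cases}
\end{equation}
Summing over shapes proves the lemma for $b=j$ and $b=j+1$.

\emph{Step 4: intermediate moments.} The exponent in the lemma is affine on either side of $b=1/\sigma$. By H\"older's inequality, it remains to treat $b=1/\sigma$ when $j<1/\sigma<j+1$. In this case $-1<\sigma j-1<0<\sigma(j+1)-1<1$, so both maxima in \eqref{eq:shape} are attained at $r=w_j$. We sort the fibres by their typical value of $w_j$, in the spirit of Wolff's two-ends reduction \cite{Wolff}.

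Fix $U$ and $x_0$ with $Z_{U,\rho}(x_0)>0$. Sample $x_1,\dots,x_{j+1}$ independently from the normalised restriction of $\mu$ to $T_U(x_0)\cap B(x_0,\rho)$. Let $\omega=\omega(U,x_0)\lesssim\rho$ be the least dyadic number such that $w_j(x_0,\dots,x_j)>\omega$ has probability at most $1/(2j+2)$. By minimality, $w_j(x_0,\dots,x_j)\ge\omega$ has probability at least $1/(2j+2)$.

With probability at least $1/2$, every submatrix formed by $j$ columns of $z=(z_1,\dots,z_{j+1})$ has $\varsigma_j\le\omega$. By the Cauchy--Binet formula, one such submatrix $z'$ satisfies
\[
 \varsigma_1(z)\cdots\varsigma_j(z)\le\sqrt{j+1}\,\varsigma_1(z')\cdots\varsigma_j(z').
\]
Since $\varsigma_i(z')\le\varsigma_i(z)$, it follows that $w_j(x_0,\dots,x_{j+1})\lesssim\omega$ with probability at least $1/2$.

Fix a dyadic $t$. Sum \eqref{eq:shape} over $w_j\ge t$ when $b=j$, and over $w_j\lesssim t$ when $b=j+1$. The two probability bounds give, for both values of $b$,
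\[
 \E_U\int_{\{\omega(U,x)=t\}}Z_{U,\rho}^b\dd\mu\lessapprox R^s\rho^{(j-1)(b-1)}t^{\sigma b-1}.
\]
By H\"older's inequality this holds at $b=1/\sigma$ as well, where the power of $t$ vanishes. Summing over $t$ finishes the proof.
\end{proof}

\section{A decomposition of the projected measure}
Fix a radial Schwartz function $\psi$ with $\hat\psi$ supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{k\in\mathbb Z}\hat\psi(2^{-k}\xi)=1$ for $\xi\ne0$. Let $\tilde\psi$ be a radial Schwartz function with Fourier support in a larger annulus and $\tilde\psi*\psi=\psi$. On a subspace, the same letters denote the kernels of the restricted multipliers, so these convolutions commute with projections. We write $\psi_k,\tilde\psi_k$ for the $L^1$-normalised dilates to scale $2^{-k}$.

For $f$ on $\R^D$, polar coordinates give
\begin{equation}\label{eq:L2}
 \E_{W\in G(D,N)}\|(\pi_W)_\#f\|_2^2=c\int|\hat f(\xi)|^2|\xi|^{N-D}\dd\xi.
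\end{equation}
For $V\subset U$ and a function $h$ on $U$, put $X_Vh=\tilde\psi*(\pi_V)_\#h$. The next lemma is the only place where \eqref{eq:K} enters.

\begin{lemma}\label{lem:xray}
Assume \eqref{eq:K}. Let $\dim U=n+1$, $0\le\theta\le1$ and $q=2+(n-1)(1-\theta)$. If $h$ is supported in $U\cap B(0,2R)$, then
\[
 \E_{V\subset U}\|X_Vh\|_{q/\theta}^q\lessapprox\|h\|_q^q,
\]
where $V$ ranges over the $n$-dimensional subspaces of $U$.
\end{lemma}

\begin{proof}
The case $\theta=1$ follows from \eqref{eq:L2}. As $\tilde\psi$ decays rapidly, $\|X_Vh\|_\infty$ is at most a constant times the largest integral of $|h|$ over a tube of radius $1$ and length $R$ perpendicular to $V$. So the case $\theta=0$ is \eqref{eq:K} with $\delta=1/R$, rescaled. Identify each $V$ measurably with $\R^n$ and apply the Riesz--Thorin theorem for mixed norms \cite{BP}, with weight $2\theta/q$ on the $L^2$ estimate.
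\end{proof}

Fix $n<N\le d$, and suppose that a splitting $\mu=\mu_U'+\mu_U''$ into positive measures is given, measurably in $U\in G(d,N)$. Define a function on $U$ by
\[
 h_U=(\psi*\nu_U)\,\mathbf 1_{B(0,2R)\cap\{|\psi*\nu_U|\le2|\psi*(\pi_U)_\#\mu_U'|\}}.
\]
By \eqref{eq:L2} and the Frostman condition,
\begin{equation}\label{eq:h2}
 \E_U\|h_U\|_2^2\lesssim\|\psi*\mu\|_1\|\psi*\mu\|_\infty\lesssim R^s.
\end{equation}
Splitting $U$ into cubes of diameter $1$ also gives, for $2\le q<\infty$,
\begin{equation}\label{eq:hq}
 \|h_U\|_q^q\lesssim\int Z_U^{q-1}\dd\mu_U',\qquad\|h_U\|_\infty\lesssim\|Z_U\|_{L^\infty(\mu_U')}.
\end{equation}
In $B(0,2R)$ we have $|\psi*\nu_U-h_U|\le2|\psi*(\pi_U)_\#\mu_U''|$. Outside this ball $\psi*\nu_U$ has $L^1$ norm $O(1)$. Since $\psi*\nu_V=X_V(\psi*\nu_U)$ for every $U\supset V$, we obtain, for $V\in G(d,n)$ and $y\in V$,
\begin{equation}\label{eq:split}
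 |\psi*\nu_V(y)|\le\E_{U\supset V}|X_Vh_U(y)|+C\,\E_{U\supset V}\int\langle y-\pi_Vx\rangle^{-2n-2}\dd\mu_U''(x)+C.
\end{equation}
We will compare the middle term with
\[
 F_V(y)=\int\langle y-y'\rangle^{-n-1}\dd\nu_V(y').
\]
The following lemma shows that a small multiple of $F_V$ is an acceptable error.

\begin{lemma}\label{lem:sum}
Let $1\le p\le\infty$ and $\eta>0$. Suppose that for every dyadic $R\ge2$,
\[
 \|\psi*\nu_V\|_p\le\varepsilon_R(V)\bigl(R^{u+n/p}+\|F_V\|_p\bigr),\qquad\E_V\varepsilon_R(V)\lesssim R^{-2\eta}.
\]
Then $(\pi_V)_\#\mu_0\in L^p$ for almost every $V$. If $p=\infty$, the density is continuous.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, $\varepsilon_{2^k}(V)=O(2^{-\eta k})$ for almost every $V$. Fix such a $V$ and allow constants to depend on it. Put $\nu=(\pi_V)_\#\mu_0$ and $a_k=\|\psi_k*\nu\|_p$. Let $P_k$ be the Poisson kernel on $V$ at height $2^{-k}$. Undoing the dilation gives
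\[
 a_k\lesssim2^{-\eta k}(1+\|P_k*\nu\|_p).
\]
Since $\hat P_k(\xi)=\exp(-2\pi2^{-k}|\xi|)$, we have $\|P_k*\tilde\psi_l\|_1\lesssim\min\{1,2^{(n+1)(k-l)}\}$. Hence
\[
 \|P_k*\nu\|_p\lesssim1+\sum_{l\ge1}\min\{1,2^{(n+1)(k-l)}\}\,a_l.
\]
So a bound $a_k=O(2^{\alpha k})$ with $0<\alpha\le n$ improves to $a_k=O(2^{(\alpha-\eta)k})$. The bound with $\alpha=n$ is trivial. Finitely many repetitions show that $a_k$ decays geometrically, and the Littlewood--Paley series of $\nu$ converges in $L^p$.
\end{proof}

\section{Choice of exponents and proof of Theorem~\ref{thm:positive}}
For $n=1$ we have $s_*=2$, and the theorem is the classical result recalled in the introduction. Let $n\ge2$. Lowering $s$ slightly, we may assume that $0<\sigma<1$ and $s\ne s_*$.

We define a function $\kappa$ as follows. If $d=n+j$, put $\kappa(b)=(j-1)(b-1)$ for all $b\ge1$. If $d>n+j$, put
\begin{equation}\label{eq:kappa}
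 \kappa(b)=(j-1)(b-1)+(\sigma b-1)_+
\end{equation}
on $[j,j+1]$, and extend $\kappa$ affinely to $[1,j]$ with $\kappa(1)=0$. When $\sigma j\le1$, formula \eqref{eq:kappa} then holds on all of $[1,j+1]$. In both cases let $q(b)=b+1+\kappa(b)$.

\begin{lemma}\label{lem:criterion}
Assume \eqref{eq:K}. Let $b$ lie in the domain of $\kappa$, let $0\le\theta\le1$, and suppose that
\begin{equation}\label{eq:conditions}
 q(b)-2=(n-1)(1-\theta),\qquad n(1-\theta)<ub.
\end{equation}
Then the conclusion of Lemma~\ref{lem:sum} holds with $p=(b+1)/\theta$.
\end{lemma}

\begin{proof}
Given $Y\ge1$, use \eqref{eq:split} with $N=n+1$ and
\[
 W_U(x)=\int_{T_U(x)}\langle x-x'\rangle\dd\mu(x'),\qquad\mu_U'=\mu|_{\{W_U\le Y\}}.
\]

\emph{The discarded part.} A random $U\supset V$ is spanned by $V$ and a random unit vector of $V^\perp$. Hence $\mathbb P(|\pi_Uz|\le1)\lesssim\langle z\rangle^{-1}\mathbf 1_{\{|\pi_Vz|\le1\}}$, and for every $y\in V$,
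\[
 \E_{U\supset V}W_U(x)\lesssim Z_V(x)\lesssim\langle y-\pi_Vx\rangle^{n+1}F_V(y).
\]
By Markov's inequality, \eqref{eq:split} becomes
\begin{equation}\label{eq:split2}
 |\psi*\nu_V|\le\E_{U\supset V}|X_Vh_U|+CF_V^2/Y+C.
\end{equation}

\emph{The retained part.} We claim that, for every $b$ in the domain of $\kappa$,
\begin{equation}\label{eq:good}
 \E_U\|h_U\|_{q(b)}^{q(b)}\lessapprox R^sY^{\kappa(b)}.
\end{equation}
Let $x\in\operatorname{spt}\mu$ satisfy $W_U(x)\le Y$, and choose a dyadic $\rho\le8R$ with $2W_U(x)\le\rho Z_U(x)<4W_U(x)$. Then
\begin{equation}\label{eq:rho}
 Z_U(x)\le2Z_{U,\rho}(x),\qquad\rho Z_U(x)\le4Y.
\end{equation}
Suppose first that $d=n+j$. Then $T_U(x)\cap B(x,\rho)$ is covered by $O(\rho^{j-1})$ unit balls, so $Z_U(x)^j\lesssim(\rho Z_U(x))^{j-1}\lesssim Y^{j-1}$. Thus $\|h_U\|_\infty\lesssim Y^{(j-1)/j}$. As $q(b)-2=j(b-1)$, the claim follows from \eqref{eq:h2}.

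If $d>n+j$, then \eqref{eq:hq} and \eqref{eq:rho} give
\[
 \|h_U\|_{q(b)}^{q(b)}\lesssim\sum_\rho(Y/\rho)^{\kappa(b)}\int Z_{U,\rho}^b\dd\mu.
\]
Lemma~\ref{lem:moment} now proves \eqref{eq:good} on $[j,j+1]$. The case $b=1$ is \eqref{eq:h2}, and H\"older's inequality covers $[1,j]$.

\emph{Level sets.} Return to the given $b,\theta$, and write $q=q(b)$, $\kappa=\kappa(b)$. For $\Gamma\ge1$ put
\[
 g_V=|\psi*\nu_V|\,\mathbf 1_{\{F_V\le\Gamma|\psi*\nu_V|\}},\qquad A_{V,t}=\{t<g_V\le2t\}.
\]
Let $t$ exceed a large constant, and take $Y=C'\Gamma^2t$ with $C'$ large. By \eqref{eq:split2}, $\E_{U\supset V}|X_Vh_U|\ge t/2$ on $A_{V,t}$. Minkowski's inequality, Lemma~\ref{lem:xray} and \eqref{eq:good} yield
\[
 t^q\,\E_V\|\mathbf 1_{A_{V,t}}\|_{q/\theta}^q\lesssim\E_U\E_{V\subset U}\|X_Vh_U\|_{q/\theta}^q\lessapprox R^s\Gamma^{2\kappa}t^\kappa.
\]
Now $q-\kappa=b+1$, and $\|\mathbf 1_A\|_{q/\theta}^q=\|\mathbf 1_A\|_p^{b+1}$ for every set $A$, also when $\theta=0$. Hence $\E_V\|t\mathbf 1_{A_{V,t}}\|_p^{b+1}\lessapprox R^s\Gamma^{2\kappa}$. Only $O(\log R)$ dyadic values of $t$ occur. Since $\|g_V\|_1\lesssim R^s$, the part where $g_V=O(1)$ has $L^p$ norm $\lesssim R^{s/p}\le R^{s/(b+1)}$. Therefore
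\[
 \|\psi*\nu_V\|_p\le\|g_V\|_p+\Gamma^{-1}\|F_V\|_p,\qquad\E_V\|g_V\|_p\lessapprox(R^s\Gamma^{2\kappa})^{1/(b+1)}.
\]
Finally, $(b+1)(u+n/p)-s=ub-n(1-\theta)>0$. Taking $\Gamma$ to be a small positive power of $R$ verifies the hypothesis of Lemma~\ref{lem:sum}.
\end{proof}

\subsection*{The case $s<s_*$}
Put
\[
 b_1=\frac{nj}{s-n\sigma},\qquad b_2=\frac{n(j+1)}s<j+1.
\]
Let $b_*=b_1$ if $d=n+j$, and $b_*=\min\{b_1,b_2\}$ otherwise. By \eqref{eq:beta2}, $\beta=(n/s)(1+1/b_*)$. The inequalities $1<\beta<2n/s$ mean that $ub_*<n$ and $b_*>1$.

Suppose that $d>n+j$. If $b_*=b_2$, then $ub_2<n$ gives $uj<n$, that is, $b_2>j$. If $b_*=b_1\le j$, then $n\sigma\le u$, while $ub_1<n$ reads $u(j-1)<n(1-\sigma)$; together these give $\sigma j<1$. So either $b_*>j$ or $\sigma j<1$, and \eqref{eq:kappa} holds near $b_*$. There we have
\[
 q(b)-2=\max\{j(b-1),\ (u+1)b-j-1\}.
\]
If $d=n+j$, the same formula holds with the second entry omitted.

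Compare the two entries with $(n-1)ub/n$. The first is smaller exactly when $b<b_1$, and the second exactly when $b<b_2$, with equality at $b_1$ and $b_2$ respectively. For $b$ slightly less than $b_*$, the equation in \eqref{eq:conditions} therefore defines $\theta$ with $0\le1-\theta<ub/n<1$, and Lemma~\ref{lem:criterion} applies. As $b\uparrow b_*$,
\[
 \frac{b+1}\theta\longrightarrow\frac{b_*+1}{1-ub_*/n}=\frac\beta{\beta-1}=p_*.
\]
Since the projections have compact support, we obtain every $p<p_*$.

\subsection*{The case $s>s_*$}
We take $\theta=0$, so we need $b$ with $q(b)-1=n<ub$. The inequality $\beta_j<1$ says that $b_0=1+(n-1)/j$ satisfies $ub_0>n$. If $d=n+j$, then $q(b_0)=n+1$ and we are done.

If $d>n+j$, we also have $\beta_{j+1}<1$, that is, $n<uj=j(j-1)+\sigma j$. When $\sigma j\le1$, this gives $b_0<j$, and again $q(b_0)=n+1$. When $\sigma j>1$, we have $j\ge2$ and
\[
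 q(1)-1=1<u,\qquad q(j)-1=uj>n.
\]
As $q$ is affine on $[1,j]$, we have $q(b)-1<ub$ on $[1,j)$, and $q(b)-1=n$ at some point of that interval. Lemma~\ref{lem:criterion} gives continuity, and Theorem~\ref{thm:positive} is proved.\qed

\section{Proof of Proposition~\ref{prop:more}}
\subsection*{Continuity without the Kakeya estimate}
Put $l=N-n$, $v=s-N$ and $b=\lceil v\rceil$, so that $vb\ge N$. Let $U$ range over $G(d,N)$. Since $l\ge4$ and $2^{l-1}+l>N$, Bourgain's estimate for the $l$-plane maximal operator \cite{Bourgain} (see also \cite{Oberlin}) applies. After rescaling, it gives an exponent $2\le P<\infty$ such that
\begin{equation}\label{eq:bourgain}
 \E_{V\subset U}\|(\pi_V)_\#f\|_\infty^P\lesssim\rho^{lP-N}\|f\|_P^P
\end{equation}
whenever $f$ is supported in a ball of $U$ of radius $O(\rho)$.

Let $\eta=v/(2P)$, and use \eqref{eq:split} with $\mu_U'=\mu|_{\{Z_U\le R^{v+\eta}\}}$. By \eqref{eq:h2}, \eqref{eq:hq} and \eqref{eq:bourgain},
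\begin{equation}\label{eq:first}
 \E_{U,V}\|X_Vh_U\|_\infty^P\lesssim R^{lP-N+s+(v+\eta)(P-2)}\le R^{uP-v/2}.
\end{equation}

To treat $\mu_U''$ we need a simple moment bound. By successive conditioning, the probability in \eqref{eq:gauss} is $\lesssim\prod_i\langle d_i\rangle^{-N}$, where $d_i$ is the distance from $z_i$ to the span of $z_1,\dots,z_{i-1}$. Inside a ball of radius $\rho\ge t$, the $t$-neighbourhood of an $(i-1)$-plane has mass $\lesssim(\rho/t)^{i-1}t^s$. Since $i-1<v$ for $i\le b$, integrating one variable at a time gives
\begin{equation}\label{eq:easy}
 \E_U\int Z_{U,\rho}^b\dd\mu\lesssim R^s\rho^{vb}.
\end{equation}

For dyadic $\rho\le2R$, let $Z^\circ_{U,\rho}(x)$ be the mass of $\{x'\in T_U(x):\rho/2<\langle x-x'\rangle\le\rho\}$. The measure $\mu_U''$ is carried by the union over $\rho$ of the sets
\[
 A_\rho=\{x\in\operatorname{spt}\mu:R^{v+\eta}<Z_U(x)\le C(\log R)Z^\circ_{U,\rho}(x)\}.
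\]
Let $S_\rho\subset U$ be the $1$-neighbourhood of $\pi_UA_\rho$. By \eqref{eq:grid} and \eqref{eq:easy},
\[
 \E_U|S_\rho|\lessapprox R^{s-(v+\eta)(b+1)}\rho^{vb}\le R^{N-\eta}(\rho/R)^{vb}\lesssim R^{-\eta}\rho^N.
\]
Take a boundedly overlapping family of balls $B\subset U$ of radius $O(\rho)$ such that every set of diameter at most $3\rho$ lies in one of them. Put $\alpha_\rho=\rho^{-l}\max_B\|(\pi_V)_\#\mathbf 1_{S_\rho\cap B}\|_\infty$. Summing \eqref{eq:bourgain} over $B$ gives $\E_{U,V}\alpha_\rho^P\lessapprox R^{-\eta}$.

Fix $V$ and a cell $\Omega=Q\cap\pi_V^{-1}I$, where $Q\subset\R^d$ and $I\subset V$ are grid cubes of diameters $\rho$ and $1$. Let $\Omega^+$ be obtained by replacing $Q$ and $I$ by their $\rho$- and $1$-neighbourhoods. The $1$-neighbourhood of $\pi_U(A_\rho\cap\Omega)$ has volume $O(\alpha_\rho\rho^l)$, so this projection meets $O(\alpha_\rho\rho^l)$ grid cubes of diameter $1$. By the Cauchy--Schwarz inequality,
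\[
 \mu(A_\rho\cap\Omega)^2\lesssim\alpha_\rho\rho^l\int_{A_\rho\cap\Omega}Z_U\dd\mu\lessapprox\alpha_\rho\rho^l\int_\Omega Z^\circ_{U,\rho}\dd\mu.
\]
For random $U\supset V$ we have $\mathbb P(|\pi_Uz|\le1)\lesssim\langle z\rangle^{-l}$. Hence $\E_{U\supset V}Z^\circ_{U,\rho}\lesssim\rho^{-l}\mu(\Omega^+)$ on $\Omega$, and a second use of Cauchy--Schwarz gives
\[
 \E_{U\supset V}\,\mu(A_\rho\cap\Omega)\lessapprox(\E_{U\supset V}\alpha_\rho)^{1/2}\mu(\Omega^+).
\]
Summing over the cells and over $\rho$, we see that the middle term of \eqref{eq:split} is $\lessapprox\sum_\rho(\E_{U\supset V}\alpha_\rho)^{1/2}F_V$. The coefficient of $F_V$ has mean $\lessapprox R^{-\eta/(2P)}$. Together with \eqref{eq:first}, this verifies the hypothesis of Lemma~\ref{lem:sum} for $p=\infty$ and proves (a).

\subsection*{Interior points}
By Frostman's lemma, a compact set $E_0\subset E$ carries a nonzero Frostman measure of exponent greater than $n+1$. We may assume that $E_0\subset B(0,1)$. For almost every $U\in G(d,n+1)$, the projection of this measure has a density $g\in H^\alpha(U)$ for some $0<\alpha<1$. The function $f=\min\{g,1\}$ is nonzero, bounded and supported in $\pi_UE_0$. It lies in $H^\alpha$, because truncation does not increase the Gagliardo seminorm.

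Thus $f_R=f(\cdot/R)$ satisfies $\|\psi*f_R\|_{n+1}^{n+1}\lesssim\|\psi*f_R\|_2^2\lesssim R^{n+1-2\alpha}$. Apply Lemma~\ref{lem:xray} with $\theta=0$ to the restriction of $\psi*f_R$ to $B(0,2R)$; the rest has $L^1$ norm $O(1)$. Undoing the dilation with $R=2^k$, we obtain
\[
 \E_{V\subset U}\|\psi_k*(\pi_V)_\#f\|_\infty\lesssim2^{-\alpha k/(n+1)}.
\]
Hence, for almost every $V\subset U$, the function $(\pi_V)_\#f$ is continuous, nonzero and supported in $\pi_VE_0$. Fubini's theorem gives (b).\qed

\end{document}
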